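# Analyticity in the Kosterlitz–Thouless phase by harmonic projections: the Coulomb gas and the XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mayer series of the two-dimensional lattice Coulomb gas converges in a disc independent of the container for every $\beta>8\pi$, and that no such disc exists for $\beta<8\pi$. We also prove that the free energies of the planar XY and Villain models are real analytic at low temperature. Projections onto harmonic fields turn each model, exactly, into a gas of weak dipoles in an auxiliary space. That gas is controlled at complex parameters by an induction based on Herglotz's theorem. No coupling constant has to be tuned.

## 1 Introduction

In this paper we prove analyticity of the free energy in the massless phase of Berezinskii, Kosterlitz and Thouless, where charges or vortices bind into neutral clusters of all sizes.

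The simplest model of such a phase is the dipole gas. Its analyticity was obtained with the renormalization group (RG) in [GK, BY]. Shen [Sh] derived its scaling limit by an RG built on conditional expectations and harmonic extensions.

For the Coulomb gas and the XY model, the massless phase was established by Fröhlich and Spencer [FS]. Marchetti and Klein [MK] reached every $\beta>8\pi$ for the dilute gas. RG analyses were given in [DH, Fa, BPR, PW], and the preprint [OA] obtains Gaussian scaling limits throughout the rough phase of the discrete Gaussian model.

To our knowledge none of these works gives analyticity. Gallavotti and Nicolò [GN] showed that the Mayer coefficients of the Coulomb gas are finite for $\beta>8\pi$, and convergence of the series was proved for a hierarchical model in [BGN]. The problem for the true interaction is recorded as open in [Lo]. For the XY model an asymptotic expansion at zero temperature is known [BFLLS].

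The obstacle is that the parameters must be complex. The method of [FS] writes the partition function as an average of positive terms, and for complex parameters these terms may cancel. The RG tunes a reference Gaussian measure to the renormalized dielectric constant, which also becomes complex.

Roughly speaking, we split a configuration into neutral polymers $\gamma$. We attach to each polymer a vector $v_\gamma$, depending on that polymer alone, so that the Coulomb energy satisfies
$$
\mathcal E\Big(\sum\gamma\Big)=\sum\big(\mathcal E(\gamma)-|v_\gamma|^2\big)+\Big|\sum v_\gamma\Big|^2,\qquad |v_\gamma|^2\le\epsilon\,\mathcal E(\gamma).
$$
Almost all of the self-energy is then available to beat the entropy, and a convergent cluster expansion brings the partition function to the form
$$
Z=\mathbb E\Big[\exp\sum_k\nu_k\cos(v_k\cdot\phi)\Big].
$$
We show that such a Gaussian integral cannot vanish when the matrix $\sum|\nu_k|v_kv_k^T$ is small.

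Several ingredients are borrowed. Isolated neutral clusters and the comparison of energy with entropy come from [FS, MK], and we organize them by Gács's islands, as in [DRS]. Replacing a cluster by its action on harmonic functions across an empty corridor is the idea of [Sh]. Gases with electric and magnetic sources go back to [Ka]. The induction in Section 5 is in the spirit of Dobrushin's induction [Do] and of the barrier method of [MSS].

## 2 Outline of the paper

### 2.1 Setting and notation

Let $\mathbb G$ be $\mathbb Z^2$ or a torus $(\mathbb Z/N\mathbb Z)^2$ with $N\ge3$, equipped with the Euclidean distance. Edges point in the positive coordinate directions. A *field* is a real square-summable function on edges. We write $\|g\|_D$ for its norm on the edges of $D$, meaning those with both ends in $D$. We have $-\Delta=\nabla^*\nabla$.

Let $\Pi$ be the orthogonal projection onto the closure of the gradients of finitely supported functions. Then $\Pi^\perp=1-\Pi$ projects onto the divergence-free fields.

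For finitely supported $\rho$ with $\sum\rho=0$, put $\rho(h)=\sum_x\rho_xh_x$, $u_\rho=(-\Delta)^{-1}\rho$ and $E_\rho=\nabla u_\rho$. For finitely supported $a$ and $h$,
$$
E_{\nabla^*a}=\Pi a,\qquad \rho(h)=(E_\rho,\nabla h),\qquad \|E_\rho\|^2\ge\tfrac18\sum_x\rho_x^2. \tag{2.1}
$$
The last bound follows by taking $h=\rho$.

A field is *harmonic on* $D$ if it equals $\nabla u$ on the edges of $D$, for some $u$ with $\Delta u=0$ on $D$. By (2.1), for a finitely supported field $g$,
$$
\text{if no edge of }\operatorname{supp}g\text{ meets }D,\text{ then }\Pi g\text{ and }\Pi^\perp g\text{ are harmonic on }D. \tag{2.2}
$$
Bold letters denote pairs of fields, and a pair is harmonic if both of its entries are. We set
$$
\boldsymbol\Pi(g_1,g_2)=(\Pi g_1,\Pi^\perp g_2),\qquad (g_1,g_2)^\star=(g_2,-g_1).
$$

### 2.2 The models

The *Coulomb gas* in a finite container $\Lambda\subset\mathbb G$ has partition function
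$$
\Xi_\Lambda(\beta,z)=\sum_{n\ge0}\frac{z^n}{n!}\sum_{x\in\Lambda^n}\ \sum_{\sigma\in\{\pm1\}^n,\ \sum\sigma_i=0}\exp\Big(-\frac\beta2\big\|E_{\sum\sigma_i\delta_{x_i}}\big\|^2\Big).
$$
A pair of opposite charges at distance $r$ has weight of order $r^{-\beta/2\pi}$. The Mayer series is the Taylor series of $|\Lambda|^{-1}\log\Xi_\Lambda$ at $z=0$.

The *XY model* has free energy
$$
f(J)=\lim_{N\to\infty}N^{-2}\log\int\prod_{xy}e^{J\cos(\theta_x-\theta_y)}\prod_x\frac{d\theta_x}{2\pi},
$$
computed on tori. In the *Villain model* the edge weight is $\sum_{m\in\mathbb Z}e^{-J(\theta_x-\theta_y+2\pi m)^2/2}$.

All three will be reduced to one gas of charges and dipoles. A *configuration* $\omega=(q,s,\kappa)$ in $\Lambda$ consists of an integer $q_x$ for each $x\in\Lambda$ and a pair $(s_e,\kappa_e)\in[-\frac12,\frac12]\times\mathbb R$ for each edge starting in $\Lambda$. These are extended by zero. The configuration is *neutral* if $\sum q_x=0$, and we then define
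$$
\rho=q-\nabla^*s,\qquad \mathbf F_\omega=(E_\rho,\Pi^\perp\kappa),\qquad \mathcal E(\omega)=\|\mathbf F_\omega\|^2,\qquad \Phi(\omega)=(\kappa,E_\rho).
$$

Let $w(q)$ and $\mu(s,\kappa)$ be complex functions with
$$
w(-q)=w(q),\qquad \mu(-s,-\kappa)=\mu(s,\kappa),\qquad w(0)=\mu(0,0)=1,
$$
where $\mu$ has countable support. Put $\|w\|=\sup_{q\ne0}|w(q)|$ and $\|\mu\|=\sum_{(s,\kappa)\ne0}|\mu(s,\kappa)|$. For real $\lambda$ define
$$
Z_\Lambda=\sum_{\omega\text{ neutral}}\mathsf w(\omega)\,e^{-\frac\beta2\mathcal E(\omega)+i\lambda\Phi(\omega)},\qquad \mathsf w(\omega)=\prod_xw(q_x)\prod_e\mu(s_e,\kappa_e). \tag{2.3}
$$
By (2.1) the sum converges absolutely if $\beta':=\operatorname{Re}\beta>0$ and both norms are finite. We write $\langle\cdot\rangle_\Lambda$ for the normalized sum.

### 2.3 Main results

**Theorem 1.** For every $b>8\pi$ there are $c,C>0$ with the following property. Suppose that
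$$
\beta'\ge b,\quad |\beta|\le2\beta',\quad |\lambda|\le\beta',\quad \|w\|\le2,\quad \tau:=\|w\|e^{-c\beta'}+\|\mu\|^{1/2}\le c .
$$
Then for every $\mathbb G$, every finite $\Lambda\subset\mathbb G$ and every finitely supported real $h$,
$$
e^{-C\tau|\Lambda|}\le|Z_\Lambda|\le e^{C\tau|\Lambda|},\qquad |\langle\rho(h)^2\rangle_\Lambda|\le C\tau|\beta|^{-1}\|\nabla h\|^2. \tag{2.4}
$$

**Theorem 2 (Coulomb gas).**

(a) For every $b>8\pi$ there is $r>0$ such that $\Xi_\Lambda$ has no zero in
$$
\{(\beta,z):\ \beta'>b,\ |\beta|<2\beta',\ |z|<r\},
$$
for any $\Lambda$. On this set the pressure $\lim|\Lambda|^{-1}\log\Xi_\Lambda$ exists along squares in $\mathbb Z^2$ and is holomorphic. In particular it is the sum of its Mayer series.

(b) If $0<\beta<8\pi$, then every disc $|z|<r$ contains a zero of $\Xi_\Lambda(\beta,\cdot)$ for some finite $\Lambda\subset\mathbb Z^2$.

The *discrete Gaussian model* on the torus is a function $\sigma:\mathbb G\to2\pi\mathbb Z$, modulo constants, with weight $e^{-\|\nabla\sigma\|^2/2\beta}$. By [BPR, Theorem 1.1] there is an integer $L$ such that, for all large $\beta$, its Laplace functional converges along $N=L^n$ to that of a Gaussian free field. In particular, with $\varphi_N(x)=\cos(2\pi x_1/N)$, the *effective temperature*
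$$
\beta_{\rm eff}(\beta)=\lim_{n\to\infty}\operatorname{Var}\big(\varphi_N(\sigma)\big)\big/\|E_{\varphi_N}\|^2 \tag{2.5}
$$
exists. Its analyticity is part of a conjecture of Lammers [La].

**Theorem 3 (spins and heights).**

(a) There are $J_0,\vartheta_0>0$ such that the free energies of the XY and Villain models extend holomorphically to $\{|J|>J_0,\ |\arg J|<\vartheta_0\}$.

(b) The function $\beta_{\rm eff}$ is real analytic for all large $\beta$.

These results need small activity or low temperature, so they do not cover the whole massless phase. We do not decide the case $\beta=8\pi$. Theorem 2(b) concerns uniformity in the container and makes no claim about the limiting pressure.

### 2.4 Plan and choice of constants

Section 3 defines the polymers and bounds their weights. Section 4 constructs the vectors $v_\gamma$. Section 5 treats the Gaussian integral and is independent of the lattice. Theorem 1 is proved in Section 6, and Theorems 2 and 3 in Section 7.

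Given $b>8\pi$, we first fix $\epsilon\in(0,\frac1{10})$ such that
$$
\xi:=(1-3\epsilon)(1-\epsilon)^2\,b/4\pi>2.
$$
We then fix $\alpha>1$ with $2\alpha^{-2}-1\ge1-\epsilon$, and use the scales
$$
\ell_j=\ell_0^{\alpha^j},\qquad L_j=\ell_j/\ell_{j-1}.
$$
Next we take $\ell_0$ so large that $L_1\ge100$, $\ell_0\ge100$, $\sum_{j\ge1}L_j^{-1}\le\epsilon/4$, and (3.2) and (4.4) below hold. The constant $c\le\epsilon/16$ is chosen last.

The symbol $C_0$ denotes absolute constants. Constants $C$ may depend on $b,\epsilon,\alpha,\ell_0$, but not on $c$.

## 3 Polymers

### 3.1 Islands

The *support* $S_\omega$ is the set of sites $x$ such that $q_x\ne0$, or $(s_e,\kappa_e)\ne0$ for an edge $e$ starting at $x$. To restrict $\omega$ to a set $Y$, we keep the charges in $Y$ and the pairs on edges starting in $Y$. We call $Y$ neutral if $\sum_Yq_x=0$.

For $j\ge1$, a *$j$-island* of a finite set $S$ is a nonempty $Y\subset S$ with
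$$
\operatorname{diam}Y\le\ell_{j-1},\qquad \operatorname{dist}(Y,S\setminus Y)>\ell_j,
$$
where the distance to the empty set is infinite. Distinct $j$-islands are disjoint, and hence more than $\ell_j$ apart.

The *level* $j(\gamma)$ of a nonzero neutral configuration $\gamma$ is the least $j\ge1$ with $\operatorname{diam}S_\gamma\le\ell_{j-1}$. We call $\gamma$ a *polymer* if $S_\gamma$ has no neutral $i$-island with $i<j(\gamma)$. Two polymers are *compatible* if
$$
\operatorname{dist}(S_\gamma,S_{\gamma'})>\ell_{\min(j(\gamma),j(\gamma'))}.
$$
Thus small polymers may lie between the charges of a large one.

**Lemma 4.** Every neutral configuration is the sum of a unique set of pairwise compatible polymers.

*Proof.* At step $j=1,2,\dots$, erase all neutral $j$-islands of the current support. The remainder stays neutral, so everything is eventually erased. Distinct pieces erased at steps $j\le k$ are more than $\ell_j$ apart.

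Let $\gamma$ be erased at step $j$, and let $i<j$. All other pieces present before step $i$ are more than $\ell_i$ away from $S_\gamma$. So an $i$-island of $S_\gamma$ was an $i$-island of the support at step $i$. It was not erased, so it is not neutral. In particular $S_\gamma$ is not an $i$-island of itself, which means that $\operatorname{diam}S_\gamma>\ell_{i-1}$. Hence $\gamma$ is a polymer of level $j$, and the pieces are compatible.

Conversely, apply the procedure to a sum of compatible polymers. Suppose that those of level at least $i$ remain before step $i$. They are more than $\ell_i$ apart, so the $i$-islands of their union are the $i$-islands of the individual supports. The neutral ones are exactly the supports of the polymers of level $i$. By induction the procedure recovers the given polymers. ∎

### 3.2 Energy and entropy

Let $H(S)$ be the minimum of $\sum_{xy\in T}\log|x-y|$ over trees $T$ with vertex set $S$.

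**Proposition 5.** A polymer $\gamma$ of level $j$ and support $S$ satisfies
$$
2\pi\,\mathcal E(\gamma)\ge(1-\epsilon)^2\big(H(S)+\log\ell_j\big)-C|S|. \tag{3.1}
$$

*Proof.* **Step 1: each island costs energy.** Let $Y$ be an $i$-island with $i<j$, and pick $y\in Y$. The total charge of $Y$ is a nonzero integer. In particular $Y\ne S$, so on a torus $N>\ell_i$.

Let $h$ be the logarithmic cutoff of (A2) centred at $y$, with radii $r=2\ell_{i-1}$ and $R=\ell_i/3$. It equals $\log(R/r)$ within distance $1$ of $Y$ and vanishes within distance $1$ of $S\setminus Y$. Hence $|\rho(h)|\ge\log(R/r)$. By (2.1), (A2) and the Cauchy–Schwarz inequality,
$$
\sum_{e\in\operatorname{supp}\nabla h}E_\rho(e)^2\ge\frac{\log^2(L_i/6)}{2\pi\log(L_i/6)+C_0}\ge\frac{1-\epsilon}{2\pi}\log L_i . \tag{3.2}
$$

The ends of the edges in $\operatorname{supp}\nabla h$ lie at distance between $\ell_{i-1}-1$ and $\ell_i/3+1$ from $S$. These edge sets are therefore disjoint for different $i$. For equal $i$ they are disjoint because their centres are more than $\ell_i$ apart. If $m_i$ is the number of $i$-islands, we obtain
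$$
2\pi\,\mathcal E(\gamma)\ge(1-\epsilon)\sum_{i=1}^{j-1}m_i\log L_i. \tag{3.3}
$$

**Step 2: there are many islands.** Let $n_i$ be the least number of parts in a partition of $S$ into sets of diameter at most $\ell_i$. Take a partition realizing $n_{i-1}$, and join two parts when their distance is at most $\ell_i$.

The isolated parts are $i$-islands. A minimal edge cover groups the other parts into stars with at least two vertices. Each star has diameter at most $5\ell_i\le\ell_{i+1}$. Hence $n_{i+1}\le(n_{i-1}+m_i)/2$.

Put $\Sigma=\sum_{i=1}^jn_{i-1}\log L_i$. Since $\log L_{i+2}=\alpha^2\log L_i$ and $n_i\le|S|$,
$$
\sum_{i=1}^{j-1}m_i\log L_i\ \ge\ \sum_{i=1}^{j-1}(2n_{i+1}-n_{i-1})\log L_i\ \ge\ (2\alpha^{-2}-1)\Sigma-2|S|\log(L_1L_2). \tag{3.4}
$$

**Step 3: the spanning tree.** Let $k(t)$ be the number of components of $S$ when points at distance at most $t$ are joined. By Kruskal's algorithm, a minimal tree has exactly $k(t)-1$ edges longer than $t$. Also $k(t)\le n_{i-1}$ for $t\ge\ell_{i-1}$, and $k(\ell_j)=1$. Therefore
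$$
H(S)+\log\ell_j=\int_1^{\ell_j}k(t)\,\frac{dt}t\le|S|\log\ell_0+\Sigma .
$$
Together with (3.3) and (3.4), this gives (3.1). ∎

Put $\bar K(\gamma)=|\mathsf w(\gamma)|\,e^{-(1-\epsilon)\beta'\mathcal E(\gamma)/2}$.

**Lemma 6.** Under the hypotheses of Theorem 1, with $c$ small, every $y\in\mathbb G$ satisfies
$$
\sum_{\gamma:\ \operatorname{dist}(y,S_\gamma)\le\ell_{j(\gamma)}}\bar K(\gamma)\,\big(1+\beta'\mathcal E(\gamma)\big)\,e^{|S_\gamma|}\le C\tau . \tag{3.5}
$$

*Proof.* We may sum over all polymers in $\mathbb G$. At most $9\ell_j^2$ sites lie within distance $\ell_j$ of $y$. By translation invariance it suffices to sum over polymers with $0\in S_\gamma$, with an extra factor $\ell_{j(\gamma)}^2$.

Split $1-\epsilon=(1-3\epsilon)+\epsilon+\epsilon$. By Proposition 5 and (2.1),
$$
\ell_j^2\,e^{-(1-3\epsilon)\beta'\mathcal E/2}\le C^{|S|}e^{-\xi H(S)},\qquad (1+\beta'\mathcal E)e^{-\epsilon\beta'\mathcal E/2}\le C,\qquad e^{-\epsilon\beta'\mathcal E/2}\le\prod_{x\in S}e^{-\epsilon\beta'\rho_x^2/16}.
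$$

We sum the last product, multiplied by $|\mathsf w|$, over configurations with support $S$. There are at most $4^{|S|}$ choices for the set of edges with $(s_e,\kappa_e)\ne0$. Suppose that it has $m$ edges and touches $t\le2m$ sites of $S$. Then:

- At a touched site, the sum over $q_x$ is at most $C$, uniformly in $s$.
- At an untouched site, $\rho_x=q_x\neq0$, and the sum is at most $C\|w\|e^{-\epsilon\beta'/16}\le C\tau$.
- The sum over the pairs $(s_e,\kappa_e)$ is at most $\|\mu\|^m\le\tau^t$.

The total is at most $(C\tau)^{|S|}$. Finally, Cayley's formula and $\xi>2$ give
$$
\sum_{S\ni0,\ |S|=n}e^{-\xi H(S)}\le\frac{n^{n-2}}{(n-1)!}\Big(\sum_{x\in\mathbb Z^2\setminus0}|x|^{-\xi}\Big)^{n-1}\le C^n .
$$
So the left side of (3.5) is at most $\sum_{n\ge1}(C\tau)^n$. ∎

## 4 Harmonic projections

### 4.1 A polymer seen from far away

Let $\gamma$ be a polymer of level $j$. Choose $x_\gamma\in S_\gamma$, depending only on $S_\gamma$. Write $\square(r)$ for the lattice square of half-side $r$ centred at $x_\gamma$, and put $D_\gamma=\square(\ell_j/4)$.

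Choose a field $a$ on the edges of $\square(2\ell_{j-1})$ with $\nabla^*a=\rho$. Put $\mathbf a_\gamma=(a,\kappa)$, so that $\mathbf F_\gamma=\boldsymbol\Pi\mathbf a_\gamma$. Let $\mathbf p_\gamma$ be the orthogonal projection of $\mathbf a_\gamma$ onto the pairs that are harmonic on $D_\gamma$ and vanish off its edges. Since $(a,\nabla u)=\rho(u)$, this projection does not depend on the choice of $a$. For a fixed support it is linear in $(\rho,\kappa)$.

There is one exception. On a torus with $N\le\ell_j$ we put $D_\gamma=\mathbb G$ and $\mathbf p_\gamma=0$. Such a polymer is compatible with no polymer of level $j$ or higher.

**Lemma 7.** For every pair $\mathbf f$,
$$
|(\mathbf F_\gamma,\mathbf f)|\le C_0\|\mathbf F_\gamma\|\,\|\boldsymbol\Pi\mathbf f\|_{D_\gamma},\qquad \|\mathbf p_\gamma\|\le C_0L_j^{-1}\|\mathbf F_\gamma\|. \tag{4.1}
$$
If $\gamma'$ is compatible with $\gamma$ and $j(\gamma')\ge j$, then
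$$
(\mathbf F_\gamma,\mathbf F_{\gamma'})=(\mathbf p_\gamma,\mathbf F_{\gamma'}),\qquad \Phi(\gamma,\gamma'):=\Phi(\gamma+\gamma')-\Phi(\gamma)-\Phi(\gamma')=(\mathbf p_\gamma^\star,\mathbf F_{\gamma'}). \tag{4.2}
$$
If moreover $j(\gamma')=j$, then $D_\gamma\cap D_{\gamma'}=\emptyset$, and $\mathbf F_{\gamma'}=\boldsymbol\Pi\mathbf p_{\gamma'}$ on the edges of $D_\gamma$.

*Proof.* The exceptional case is trivial, so we exclude it. Put $D'=\square(5\ell_{j-1})$. Let $\mathbf g=(g_1,g_2)$, where $g_1$ is a gradient on $D'$ and $g_2$ is divergence-free there. By (A3), $\mathbf g$ agrees on $\operatorname{supp}\mathbf a_\gamma$ with some $\tilde{\mathbf g}\in\operatorname{ran}\boldsymbol\Pi$ of norm at most $C_0\|\mathbf g\|_{D'}$. Hence
$$
|(\mathbf a_\gamma,\mathbf g)|=|(\mathbf F_\gamma,\tilde{\mathbf g})|\le C_0\|\mathbf F_\gamma\|\,\|\mathbf g\|_{D'} .
$$
The choice $\mathbf g=\boldsymbol\Pi\mathbf f$ gives the first bound in (4.1). For the second, take $\mathbf g=\mathbf p_\gamma$. Then $(\mathbf a_\gamma,\mathbf p_\gamma)=\|\mathbf p_\gamma\|^2$, and $\|\mathbf p_\gamma\|_{D'}\le C_0L_j^{-1}\|\mathbf p_\gamma\|$ by (A4).

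The sources $\rho',\kappa'$ of $\gamma'$ do not meet $D_\gamma$, so $\mathbf F_{\gamma'}$ is harmonic on $D_\gamma$. Thus
$$
(\mathbf F_\gamma,\mathbf F_{\gamma'})=(\mathbf a_\gamma,\mathbf F_{\gamma'})=(\mathbf p_\gamma,\mathbf F_{\gamma'}).
$$
Since $(a,\kappa')=0$, we also have
$$
\Phi(\gamma,\gamma')=(\kappa,E_{\rho'})+(\kappa',\Pi a)=(\kappa,E_{\rho'})-(a,\Pi^\perp\kappa')=(\mathbf a_\gamma^\star,\mathbf F_{\gamma'})=(\mathbf p_\gamma^\star,\mathbf F_{\gamma'}).
$$

For equal levels the squares are disjoint because $|x_\gamma-x_{\gamma'}|>\ell_j$. If $\mathbf g$ is supported on the edges of $D_\gamma$, then $\boldsymbol\Pi\mathbf g$ is harmonic on $D_{\gamma'}$ by (2.2). So $(\mathbf g,\mathbf F_{\gamma'})=(\boldsymbol\Pi\mathbf g,\mathbf a_{\gamma'})=(\mathbf g,\boldsymbol\Pi\mathbf p_{\gamma'})$. ∎

### 4.2 The auxiliary space

Put $\delta_0=\epsilon/2$ and $\delta_i=1/L_i$ for $i\ge1$. Let $d_j=\delta_0+\dots+\delta_{j-1}$, so that $d_j\le3\epsilon/4$.

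Consider the orthogonal sum of copies of the space of pairs, with one copy for each of the labels $0$ and $i,i',i''$ ($i\ge1$). Its scalar product is written with a dot. For a polymer of level $j$, define $v_\gamma$ by
$$
v_\gamma^{i}=\sqrt{\delta_i}\,\mathbf F_\gamma\quad(0\le i<j),\qquad v_\gamma^{j}=\frac{1-d_j}{\sqrt{\delta_j}}\,\mathbf p_\gamma,\qquad v_\gamma^{j'}=\sqrt{1-d_j}\;\boldsymbol\Pi\mathbf p_\gamma,\qquad v_\gamma^{j''}=\frac{\mathbf p_\gamma^\star}{\sqrt{\delta_j}} ,
$$
with all other components zero. Note that $v_{-\gamma}=-v_\gamma$.

Define the real symmetric form $A(v,\tilde v)=A_0(v,\tilde v)+A_0(\tilde v,v)$, where
$$
A_0(v,\tilde v)=\sum_{i\ge1}\Big(v^{i''},\ \tilde v^{i}+\tfrac12\sqrt{\tfrac{\delta_i}{1-d_i}}\;\tilde v^{i'}\Big).
$$
Its norm is at most $3$, and it does not involve the component $0$.

**Proposition 8.** Compatible polymers satisfy
$$
v_\gamma\cdot v_{\gamma'}=(\mathbf F_\gamma,\mathbf F_{\gamma'}),\qquad A(v_\gamma,v_{\gamma'})=\Phi(\gamma,\gamma'). \tag{4.3}
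$$
Every polymer of level $j$ satisfies
$$
|v_\gamma|^2\le(d_j+C_0/L_j)\,\mathcal E(\gamma)\le\epsilon\,\mathcal E(\gamma). \tag{4.4}
$$
For every vector $f$ there is a function $m_f\ge0$ on edges, with $\sum_em_f(e)\le2|f|^2$, such that for all $\gamma$
$$
(v_\gamma\cdot f)^2\le C_0\,\mathcal E(\gamma)\sum_{e\text{ in }D_\gamma}m_f(e). \tag{4.5}
$$

*Proof.* Suppose first that $j=j(\gamma)<j(\gamma')$. Only the components $0,\dots,j$ contribute to the scalar product, which equals
$$
d_j(\mathbf F_\gamma,\mathbf F_{\gamma'})+(1-d_j)(\mathbf p_\gamma,\mathbf F_{\gamma'}).
$$
Also $A_0(v_\gamma,v_{\gamma'})=(\mathbf p_\gamma^\star,\mathbf F_{\gamma'})$ and $A_0(v_{\gamma'},v_\gamma)=0$. So (4.2) gives (4.3).

Suppose next that both levels equal $j$. Then $\mathbf p_\gamma$ and $\mathbf p_{\gamma'}$ have disjoint supports. The scalar product is
$$
d_j(\mathbf F_\gamma,\mathbf F_{\gamma'})+(1-d_j)(\mathbf p_\gamma,\boldsymbol\Pi\mathbf p_{\gamma'}),
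$$
and $A_0(v_\gamma,v_{\gamma'})=\frac12(\mathbf p_\gamma^\star,\boldsymbol\Pi\mathbf p_{\gamma'})$. By Lemma 7 these equal $(\mathbf F_\gamma,\mathbf F_{\gamma'})$ and $\frac12\Phi(\gamma,\gamma')$. Exchanging the two polymers gives the other half of $\Phi(\gamma,\gamma')$.

For (4.4), use $|v_\gamma|^2\le d_j\mathcal E(\gamma)+3L_j\|\mathbf p_\gamma\|^2$ and (4.1).

For (4.5), let $m_f(e)$ be the sum of $|f^\iota(e)|^2+|\boldsymbol\Pi f^\iota(e)|^2$ over all labels $\iota$. The components $i<j$ are bounded by the first inequality in (4.1) and the Cauchy–Schwarz inequality, since $\sum\delta_i\le1$. The other three are bounded using the support of $\mathbf p_\gamma$ and $\delta_j^{-1/2}\|\mathbf p_\gamma\|\le C_0\|\mathbf F_\gamma\|$. ∎

## 5 Gaussian integrals with complex covariance

For a real positive semidefinite $n\times n$ matrix $Q$, let $\mathcal D(Q)$ be the convex set of complex symmetric matrices $B$ with $\operatorname{Re}B-Q$ positive definite. For $B\in\mathcal D(0)$, let $\mathbb E_B$ be the normalized integral over $\mathbb R^n$ with weight $e^{-\phi\cdot B\phi/2}$. Then $\operatorname{Re}B^{-1}>0$ and $\mathbb E_Be^{iv\cdot\phi}=e^{-v\cdot B^{-1}v/2}$.

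Let $\mathcal P$ be the set of continuous functions $O$ of polynomial growth such that $\operatorname{Re}\mathbb E_BO\ge0$ on $\mathcal D(0)$. For real $v$ and $\vartheta$, it contains $(v\cdot\phi)^2$ and $1-e^{i\vartheta}\cos(v\cdot\phi)$.

A bounded continuous function $W$ is *$Q$-admissible* if, for every $B\in\mathcal D(Q)$,

- $\mathbb E_BW\ne0$, and
- $\langle O\rangle_{W,B}:=\mathbb E_B[OW]/\mathbb E_B[W]$ has nonnegative real part for all $O\in\mathcal P$.

The constant $1$ is $0$-admissible. Admissibility implies
$$
|\langle\cos(v\cdot\phi)\rangle_{W,B}|\le1\qquad(v\in\mathbb R^n,\ B\in\mathcal D(Q)). \tag{5.1}
$$
We write $\langle O;O'\rangle=\langle OO'\rangle-\langle O\rangle\langle O'\rangle$.

**Lemma 9.** Let $W$ be $Q$-admissible, $\delta>0$, $B\in\mathcal D(Q+\delta vv^T)$ and $O\in\mathcal P$. Then
$$
|\langle O;\cos(v\cdot\phi)\rangle_{W,B}|\le\delta^{-1}\operatorname{Re}\langle O\rangle_{W,B}.
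$$

*Proof.* Put $X=v\cdot\phi$ and $\langle\cdot\rangle=\langle\cdot\rangle_{W,B}$. The function $g(a)=\langle O\rangle_{W,B+avv^T}$ is holomorphic with nonnegative real part on $\operatorname{Re}a>-\delta$.

Apply Herglotz's theorem in the variable $a/(a+2\delta)$. It gives a positive measure $m$ on the unit circle, of mass $\operatorname{Re}g(0)$, such that for $u>0$
$$
g(1/u)-g(0)=\int\frac{2\zeta\,m(d\zeta)}{1+2\delta u-\zeta}=\int_0^\infty e^{-ut}k(t)\,dt,\qquad k(t)=\frac1\delta\int\zeta e^{-t(1-\zeta)/2\delta}\,m(d\zeta).
$$
Since $\operatorname{Re}(1-\zeta)\ge0$, we have $|k(t)|\le\delta^{-1}\operatorname{Re}g(0)$.

Put $c_t=(2t)^{-1/2}\cos(\sqrt{2t}\,X)$. Its Laplace transform in $t$ is $\sqrt{\pi/2u}\;e^{-X^2/2u}$. By the definition of $g$,
$$
\langle O;e^{-X^2/2u}\rangle=\big(g(1/u)-g(0)\big)\langle e^{-X^2/2u}\rangle .
$$
The functions $\langle c_t\rangle$ and $\langle O;c_t\rangle$ are continuous for $t>0$ and bounded by a multiple of $t^{-1/2}$. Uniqueness of Laplace transforms therefore gives
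$$
\langle O;c_t\rangle=\int_0^tk(t-t')\,\langle c_{t'}\rangle\,dt' .
$$
Take $t=\frac12$. By (5.1), $\int_0^{1/2}|\langle c_{t'}\rangle|\,dt'\le\int_0^{1/2}(2t')^{-1/2}dt'=1$. ∎

**Proposition 10.** Let $\nu_k\in\mathbb C$ and $v_k\in\mathbb R^n$ satisfy $\sum_k|\nu_k|(1+|v_k|^2)<\infty$. Put
$$
W=\exp\sum_k\nu_k\cos(v_k\cdot\phi),\qquad Q=\sum_k|\nu_k|\,v_kv_k^T .
$$
Then $W$ is $Q$-admissible. If $B\in\mathcal D(0)$ and $Q\le\vartheta\operatorname{Re}B$ with $0\le\vartheta\le\frac12$, then for real $f$
$$
\big|\log|\mathbb E_BW|\big|\le\sum_k|\nu_k|,\qquad \big|\langle(f\cdot\phi)^2\rangle_{W,B}-f\cdot B^{-1}f\big|\le4\vartheta\operatorname{Re}(f\cdot B^{-1}f). \tag{5.2}
$$

*Proof.* **One factor.** Suppose that $U$ is $R$-admissible and $0<|z|<1$. Let $U'=U\,(1+z\cos X)$ with $X=v\cdot\phi$, and let $\delta=|z|/(1-|z|)$. For $B\in\mathcal D(R+\delta vv^T)$, (5.1) gives
$$
|1+z\langle\cos X\rangle_{U,B}|\ge1-|z|,
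$$
so $\mathbb E_BU'\neq0$. Moreover
$$
\langle O\rangle_{U',B}=\langle O\rangle_{U,B}+\frac{z\,\langle O;\cos X\rangle_{U,B}}{1+z\langle\cos X\rangle_{U,B}} .
$$
For $O\in\mathcal P$, Lemma 9 bounds the modulus of the last term by $\operatorname{Re}\langle O\rangle_{U,B}$. So $U'$ is $(R+\delta vv^T)$-admissible.

**The limit.** By induction, for large $m$ the function
$$
W_m=\prod_{k\le m}\Big(1+\frac{\nu_k}m\cos(v_k\cdot\phi)\Big)^m
$$
is $Q_m$-admissible, where
$$
Q_m=\sum_{k\le m}\frac{|\nu_k|}{1-|\nu_k|/m}\,v_kv_k^T\longrightarrow Q .
$$
The $W_m$ are uniformly bounded and converge pointwise to $W$. Hence $\mathbb E_B[OW_m]\to\mathbb E_B[OW]$ locally uniformly in $B$. Since $\mathbb E_{tI}W\to W(0)\ne0$ as $t\to\infty$, Hurwitz's theorem shows that $\mathbb E_BW$ has no zero on $\mathcal D(Q+\eta I)$, for any $\eta>0$. The positivity condition passes to the limit. Thus $W$ is $Q$-admissible.

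**The bounds.** For complex $t$, let $W^t$ be obtained by replacing each $\nu_k$ with $t\nu_k$. It is $|t|Q$-admissible, and $B\in\mathcal D(|t|Q)$ for $|t|<1/\vartheta$. By (5.1),
$$
\Big|\frac d{dt}\log\mathbb E_BW^t\Big|\le\sum_k|\nu_k|,
$$
which gives the first bound. The function $G(t)=\langle(f\cdot\phi)^2\rangle_{W^t,B}$ is holomorphic with nonnegative real part on $|t|<1/\vartheta$. Carathéodory's inequality gives
$$
|G(1)-G(0)|\le\frac{2\vartheta}{1-\vartheta}\operatorname{Re}G(0),
$$
which implies the second bound. ∎

## 6 Proof of Theorem 1

**Step 1: a Gaussian representation.** From now on polymers are supported in $\Lambda$. There are finitely many supports, and for each support $v_\gamma$ is linear in $(\rho,\kappa)$. So in each component the vectors $v_\gamma$ span a finite-dimensional space, and only finitely many components occur. We identify the sum of these spaces with $\mathbb R^n$ and regard $A$ as a matrix on it.

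Put $\Gamma=\beta I-i\lambda A$ and $B=\Gamma^{-1}$. Since $\operatorname{Re}\Gamma=\beta'I$ and $\|\Gamma\|\le5\beta'$,
$$
\operatorname{Re}B=\beta'BB^*\ge(25\beta')^{-1}I. \tag{6.1}
$$
Define the renormalized activity
$$
K(\gamma)=\mathsf w(\gamma)\exp\Big(-\frac\beta2\mathcal E(\gamma)+i\lambda\Phi(\gamma)+\frac12v_\gamma\cdot\Gamma v_\gamma\Big).
$$
Then $K(-\gamma)=K(\gamma)$, and $|K(\gamma)|\le\bar K(\gamma)$ by (4.4).

Let $\omega=\sum\gamma$ be the decomposition of Lemma 4, and put $V=\sum v_\gamma$. By (4.3), the term of $\omega$ in (2.3) equals $e^{-V\cdot\Gamma V/2}\prod K(\gamma)$. Hence
$$
Z_\Lambda=\mathbb E_BW,\qquad W(\phi)=\sum_{\text{compatible sets}}\ \prod_\gamma K(\gamma)e^{iv_\gamma\cdot\phi}. \tag{6.2}
$$
The series converges absolutely, because $\sum_\gamma|K(\gamma)|e^{|S_\gamma|}\le C\tau|\Lambda|$ by Lemma 6.

**Step 2: exponentiation.** If $\gamma'$ is incompatible with $\gamma$, then $\operatorname{dist}(y,S_{\gamma'})\le\ell_{j(\gamma')}$ for some $y\in S_\gamma$. For small $c$, Lemma 6 gives the Kotecký–Preiss condition for the doubled activities:
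$$
\sum_{\gamma'\text{ incompatible with }\gamma}2|K(\gamma')|\,e^{|S_{\gamma'}|}\le|S_\gamma| .
$$
Under this condition and the summability above, [Ue, Theorem 1] provides symmetric coefficients $\psi$, depending only on the incompatibility graph, such that
$$
W(\phi)=\exp\sum_{m\ge1}\ \sum_{\gamma_1,\dots,\gamma_m}\psi(\gamma_1,\dots,\gamma_m)\prod_{l=1}^mK(\gamma_l)e^{iv_{\gamma_l}\cdot\phi},
$$
$$
\sum_{m\ge1}m\sum_{\gamma_2,\dots,\gamma_m}|\psi(\gamma_1,\dots,\gamma_m)|\prod_{l=2}^m2|K(\gamma_l)|\le e^{|S_{\gamma_1}|}. \tag{6.3}
$$

Changing the signs of all the $\gamma_l$ shows that the exponentials can be replaced by cosines. So $W$ has the form required in Proposition 10. The index $k$ runs over tuples of polymers, with $\nu_k=\psi\prod K(\gamma_l)$ and $v_k=\sum v_{\gamma_l}$. By (6.3), $\sum|\nu_k|\le C\tau|\Lambda|$.

To bound $Q$, use $(\sum_lv_{\gamma_l}\cdot f)^2\le2^{m-1}\sum_l(v_{\gamma_l}\cdot f)^2$. Then (6.3), (4.5) and Lemma 6 give
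$$
f\cdot Qf\ \le\ \sum_\gamma|K(\gamma)|e^{|S_\gamma|}(v_\gamma\cdot f)^2\ \le\ C_0\sum_em_f(e)\sum_{\gamma:\ e\text{ in }D_\gamma}\bar K(\gamma)\,\mathcal E(\gamma)\,e^{|S_\gamma|}\ \le\ \frac{C\tau}{\beta'}|f|^2 .
$$
By (6.1), $Q\le\vartheta\operatorname{Re}B$ with $\vartheta=C\tau$, which is at most $\frac12$ if $c$ is small. The first bound in (2.4) now follows from (5.2).

**Step 3: the response.** Let $f$ be the projection onto $\mathbb R^n$ of the vector whose only nonzero component is $\delta_0^{-1/2}(\nabla h,0)$, at the label $0$. Then
$$
V\cdot f=\rho(h),\qquad \Gamma f=\beta f,\qquad |f|^2\le\|\nabla h\|^2/\delta_0 .
$$
Since
$$
\mathbb E_B[(f\cdot\phi)^2e^{iV\cdot\phi}]=\big(\beta|f|^2-\beta^2(V\cdot f)^2\big)e^{-V\cdot\Gamma V/2},
$$
formula (6.2) gives $\langle(f\cdot\phi)^2\rangle_{W,B}=\beta|f|^2-\beta^2\langle\rho(h)^2\rangle_\Lambda$. The second bound in (5.2) completes the proof. ∎

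## 7 Proofs of Theorems 2 and 3

We use Vitali's theorem in the following form. Consider holomorphic functions on a domain in $\mathbb C^k$ whose real parts are locally uniformly bounded above. If they converge on a nonempty open subset of $\mathbb R^k$, then they converge locally uniformly on the domain.

### 7.1 The Coulomb gas above $8\pi$

Summing over particle numbers at fixed total charge per site gives $\Xi_\Lambda=I_0(2z)^{|\Lambda|}Z_\Lambda$, with $\|\mu\|=0$ and $w(q)=I_q(2z)/I_0(2z)$. Here $I_q$ is the modified Bessel function. As $\|w\|=O(|z|)$, Theorem 1 gives the zero-free domain of Theorem 2(a). On this convex domain $|\Lambda|^{-1}\log\Xi_\Lambda$ is holomorphic, with real part at most $2|z|$.

Now let $\beta,z>0$, and let $\Lambda,\Lambda'\subset\mathbb Z^2$ be disjoint. In $\Xi_{\Lambda\cup\Lambda'}$ keep only the configurations that are neutral in each set. Their mutual energy is odd under charge reversal in $\Lambda'$, so Jensen's inequality gives $\Xi_{\Lambda\cup\Lambda'}\ge\Xi_\Lambda\Xi_{\Lambda'}$. Since $1\le\Xi_\Lambda\le e^{2z|\Lambda|}$, the pressure exists along squares by superadditivity. Vitali's theorem proves Theorem 2(a). ∎

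### 7.2 The Coulomb gas below $8\pi$

Put $g=\beta/2\pi<4$, and suppose that some disc $|z|<r$ is zero-free for all $\Lambda$. By Carathéodory's inequality, the Taylor coefficients of $\log\Xi_\Lambda$ satisfy
$$
|b_k(\Lambda)|\le4r^{1-k}|\Lambda|. \tag{7.1}
$$
We have $b_k(\Lambda)=\frac1{k!}\sum_{x\in\Lambda^k}U(x)$, where
$$
U(x)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{Y\in\pi}M(x_Y).
$$
Here $\pi$ runs over the partitions of $\{1,\dots,k\}$, and $M(x_Y)$ is the sum of the Boltzmann weights over neutral choices of signs on $Y$.

If $g\le2$, then (A1) bounds $b_2(\Lambda)$ below by a positive multiple of $\sum_{x\neq y}|x-y|^{-g}$. This contradicts (7.1) for large squares.

If $2<g<4$, fix $k=2n$ with $n(4-g)>2$. For distinct points of $\mathbb R^2$, define $U_0$ like $U$, with $M$ replaced by
$$
M_0(y_Y)=\sum_{\sigma\text{ neutral}}\ \prod_{i<l,\ i,l\in Y}|y_i-y_l|^{g\sigma_i\sigma_l}.
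$$
Neutrality gives $\sum_{i<l}\sigma_i\sigma_l=-|Y|/2$. By (A1), as $R\to\infty$,
$$
R^{gn}U(Ry)=e^{-\beta c_0n}\,U_0(y)+o(1), \tag{7.2}
$$
uniformly for $y$ in compact sets of distinct points with $Ry_i\in\mathbb Z^2$.

We claim that $U_0\not\equiv0$. It is a linear combination of monomials $\prod_{i<l}|y_i-y_l|^{g\epsilon_{il}}$ with $\epsilon_{il}\in\{0,\pm1\}$. Write $|y_i-y_l|^2=(\zeta_i-\zeta_l)(\bar\zeta_i-\bar\zeta_l)$ in complex coordinates. An identity $U_0\equiv0$ would persist under analytic continuation in $\zeta$, with $\bar\zeta$ held fixed.

Let $T_{il}$ denote continuation of $\zeta_i$ along a loop that winds once around $\zeta_l$ and around no other point. It multiplies a monomial by $e^{i\pi g\epsilon_{il}}$. The operator $\prod_{i<l}(T_{il}-1)$ therefore kills all terms coming from partitions with more than one block. It multiplies the remaining term $M_0(y)$ by
$$
(e^{i\pi g}-1)^{n(n-1)}(e^{-i\pi g}-1)^{n^2}\ne0 .
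$$
Since $M_0>0$, the claim follows.

Choose disjoint closed squares $B_1,\dots,B_{2n}$ such that $U_0$ has no zero on their product, and put $\Lambda_i=RB_i\cap\mathbb Z^2$. By inclusion and exclusion,
$$
\sum_{Y\subset\{1,\dots,2n\}}(-1)^{|Y|}\,b_{2n}\Big(\bigcup_{i\in Y}\Lambda_i\Big)=\sum_{x\in\Lambda_1\times\dots\times\Lambda_{2n}}U(x).
$$
The left side is $O(R^2)$ by (7.1). The right side has exact order $R^{n(4-g)}$ by (7.2). This contradiction proves Theorem 2(b). ∎

### 7.3 The XY and Villain models

Let $J$ be large and real, and let $J'$ be complex with $J'/J$ close to $1$. Put $\beta=4\pi^2J$, and define on $\mathbb R/\mathbb Z$
$$
F(t)=e^{J'(\cos2\pi t-1)},\qquad \Theta(t)=\sum_{m\in\mathbb Z}e^{-\beta(t+m)^2/2}.
$$
For the Villain model take $F(t)=\sum_me^{-2\pi^2J'(t+m)^2}$ instead.

**Lemma 11.** There is an expansion
$$
F(t)=\sum_{s,k}c_{s,k}\,e^{2\pi ik(t-s)}\,\Theta(t-s),
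$$
over $k\in\mathbb Z$ and finitely many $s\in[-\frac12,\frac12]$, with $c_{-s,-k}=c_{s,k}$. As $J\to\infty$ and $J'/J\to1$,
$$
|c_{0,0}-1|+\sum_{(s,k)\ne0}|c_{s,k}|\to0 .
$$

*Proof.* Let $M$ be an odd integer with $|M-\sqrt\beta|\le1$, and let $s$ run over $M^{-1}\mathbb Z\cap[-\frac12,\frac12]$. Fix an even $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Put $r=F-\Theta$ and
$$
g_s(t)=r(s+t)\,\chi(Mt)/\Theta(t)\qquad(|t|\le\tfrac12),
$$
extended periodically. Then $r(t)=\sum_sg_s(t-s)\Theta(t-s)$. We take $c_{s,k}=\hat g_s(k)+1_{(s,k)=0}$. The symmetry follows from $g_{-s}(-t)=g_s(t)$.

On $|t|\le1/M$ we have $\Theta\ge1/C_0$ and $|\Theta'|\le C_0M$. The Cauchy–Schwarz inequality and Parseval's identity give
$$
\sum_k|\hat g_s(k)|\le C_0\sqrt M\,\big(\|g_s\|_2+M^{-1}\|g_s'\|_2\big)\le C_0\sup_{|t-s|\le1/M}\big(|r(t)|+M^{-1}|r'(t)|\big).
$$
In the variable $x=Mt$, both $F$ and $\Theta$ converge to $e^{-x^2/2}$ locally in $C^1$. On $|x|\le M/2$, they and their $x$-derivatives are bounded by $C_0e^{-x^2/C_0}$. For the XY weight this uses $1-\cos2\pi t\ge8t^2$. So the sum over $s$ tends to zero by dominated convergence. ∎

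*Proof of Theorem 3(a).* On the torus put
$$
\tilde Z_N(J')=\int_{\mathcal A}\prod_eF(\eta_e)\,d\eta,
$$
where $\mathcal A$ is the compact group of $\mathbb R/\mathbb Z$-valued edge functions with $\nabla^*\eta=0$, equipped with its Haar probability measure.

On the dual torus, an element of $\mathcal A$ is the gradient of an angle $\theta/2\pi$ plus a twist along each of two seams. So $\tilde Z_N$ is the spin partition function averaged over twists, up to the factor $e^{-2N^2J'}$ in the XY case. For real $J'$ the twists change the partition function by a factor $e^{O(N)}$. By Vitali's theorem it therefore suffices to show that $\tilde Z_N(J')\ne0$ for all $N$, whenever $J$ is large and $|J'/J-1|$ is smaller than an absolute constant.

By Lemma 11, $F$ is the periodization of
$$
F_0(t)=\sum_{s,k}c_{s,k}\,e^{-\beta(t-s)^2/2+2\pi ik(t-s)} .
$$
Lifting $\eta$ to a real field gives, up to a positive factor,
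$$
\tilde Z_N(J')\propto\sum_{q\text{ integer, neutral}}\ \int_{\nabla^*\eta=q}\prod_eF_0(\eta_e)\,d\eta .
$$

Expand the product and put $\kappa_e=2\pi k_e/\beta$. Write $\eta-s=E_\rho+\psi$, where $\rho=q-\nabla^*s$ and $\psi\in\operatorname{ran}\Pi^\perp$. The Gaussian integral over $\psi$ is a fixed positive multiple of
$$
\exp\Big(-\frac\beta2\|E_\rho\|^2-\frac\beta2\|\Pi^\perp\kappa\|^2+i\beta(\kappa,E_\rho)\Big).
$$
All these sums and integrals converge absolutely.

Thus $\tilde Z_N(J')$ is a nonzero multiple of (2.3), with
$$
\Lambda=\mathbb G,\qquad \lambda=\beta,\qquad w\equiv1,\qquad \mu(s,2\pi k/\beta)=c_{s,k}/c_{0,0}.
$$
By Lemma 11, $\tau\to0$ as $J\to\infty$ and $J'/J\to1$. Theorem 1 applies with $b=9\pi$. ∎

### 7.4 The effective temperature

Take $\Lambda=\mathbb G$ a torus, $w\equiv1$ and $\|\mu\|=0$. For $\varphi$ with $\sum\varphi=0$, Poisson summation gives
$$
\mathbb E\,e^{i\varphi(\sigma)}=Z_\Lambda^{-1}\sum_qe^{-\beta\|E_{q+\varphi}\|^2/2}
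$$
for the discrete Gaussian model. Hence the ratio in (2.5) equals
$$
\beta-\beta^2\,\langle q(u_{\varphi_N})^2\rangle_\Lambda\big/\|\nabla u_{\varphi_N}\|^2 .
$$
By Theorem 1, this expression is holomorphic and bounded by $C|\beta|$ on the set where $|\beta|<2\beta'$ and $\beta'$ is large, uniformly in $N$. It converges for large real $\beta$ by (2.5). Vitali's theorem proves Theorem 3(b). ∎

## Appendix A. Lattice estimates

**(A1) The potential kernel.** On $\mathbb Z^2$ we have $u_\rho=-\mathfrak a*\rho$, where $\mathfrak a(0)=0$ and
$$
\mathfrak a(x)=\frac1{2\pi}\log|x|+c_0+O(|x|^{-2}).
$$
See [LL, Theorem 4.4.4].

**(A2) The logarithmic cutoff.** Let $3\le r<R$ and $h(x)=\min\{\log(R/r),\log_+(R/|x|)\}$. Then
$$
\|\nabla h\|^2\le2\pi\log(R/r)+C_0 .
$$
Indeed, the two edges starting at $x$ contribute at most $|x|^{-2}+C_0|x|^{-3}$, and they contribute nothing unless $r-1<|x|<R+1$.

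**(A3) Localization.** Let $r\ge4$. Suppose that $g$ is a gradient on $\square(5r)$. Then there is $\tilde g\in\operatorname{ran}\Pi$ that equals $g$ on the edges of $\square(2r)$ and satisfies $\|\tilde g\|\le C_0\|g\|_{\square(5r)}$.

To see this, write $g=\nabla u$, where $u$ has mean zero on $\square(5r)$. Put $\tilde g=\nabla(\chi u)$, where $\chi$ equals $1$ on $\square(3r)$, vanishes outside $\square(4r)$, and is $1/r$-Lipschitz. The bound follows from the Poincaré inequality for a square.

If instead $g$ is divergence-free on $\square(5r)$, then it is the rotated gradient of a function on the faces. The same construction on the dual lattice gives $\tilde g\in\operatorname{ran}\Pi^\perp$ with the same properties.

**(A4) Harmonic fields.** If $g$ is harmonic on $\square(R)$ and $4\le r\le R/4$, then
$$
\|g\|_{\square(r)}\le C_0\,(r/R)\,\|g\|_{\square(R)} .
$$
Each coordinate of $g$ is a harmonic function on $\square(R-1)$. The lattice mean value inequality (see [Sh, Section 3.3]) gives $g(e)^2\le C_0R^{-2}\|g\|_{\square(R)}^2$ for each edge of $\square(r)$. Summing over these edges proves the bound.
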